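# Tensor products of modules over restricted quantum groups of arbitrary type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kondo and Saito decomposed the tensor products of modules over $\overline U_q(\mathfrak{sl}_2)$ and found that they need not commute. We extend their rule for the continuous parameters, and their non-commutativity theorem, to every simple Lie algebra, at roots of unity of odd or even order. We compute the support variety of every tensor product, classify the thick one-sided tensor ideals, and, for $q^4\ne1$, decide when the Green ring is commutative. In odd order this proves the tensor product property for Lusztig's small quantum groups and determines their Balmer spectrum in all types.

## 1. Results

### 1.1 Setting

Let $k$ be algebraically closed of characteristic $0$. Let $\mathfrak g$ be a simple Lie algebra with simple roots $\alpha_i$ and fundamental weights $\omega_i$ ($i\in I$), root lattice $Q$ and weight lattice $X$. Normalize $(\alpha_i,\alpha_i)=2d_i$ with $\min d_i=1$.

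Let $q$ be a root of unity. Let $\ell$, $\ell_\beta$ and $n_i$ be the orders of $q^2$, $q^{(\beta,\beta)}$ and $q_i=q^{d_i}$. Our only standing assumption is
$$\ell>\max d_i .$$
In simply laced type this just says $q\neq\pm1$.

The restricted quantum group $u=\overline U_q(\mathfrak g)$ has generators $E_i,F_i,K_i$, the usual relations, and
$$E_\beta^{\ell_\beta}=F_\beta^{\ell_\beta}=0\quad(\beta>0),\qquad K_i^{n_i}=1 .$$
As in [KS], $\Delta E_i=E_i\otimes K_i+1\otimes E_i$ and $\Delta F_i=F_i\otimes1+K_i^{-1}\otimes F_i$. Modules called $L,M,N$ are finite-dimensional.

Every $u$-module has weights in $X/\Lambda$, where $\Lambda=\bigoplus n_i\mathbb Z\omega_i$. Put
$$\Pi=X/(Q+\Lambda).$$
This is the character group of the group of central grouplike elements of $u$. A module has *degree* $\lambda$ if its weights lie in $\lambda+Q+\Lambda$. Every module is a direct sum of modules having a degree.

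For $\lambda\in X$, let ${}^\lambda M$ be $M$ with $E_i$ rescaled by $q^{-(\lambda,\alpha_i)}$ and $F_i$ by $q^{(\lambda,\alpha_i)}$. This is a twist by a Hopf automorphism, which is inner for $\lambda\in Q+\Lambda$.

Let $\mathsf H=H^{\rm ev}(u,k)$ and $\mathbb P=\operatorname{Proj}\mathsf H$. The *support* $\mathcal V(M)\subseteq\mathbb P$ is the zero set of the kernel of
$$\mathsf H\to\operatorname{Ext}^*_u(M,M),\qquad\zeta\mapsto\zeta\otimes \mathrm{id}_M .$$
It is empty exactly when $M$ is projective. The twists give an action of $\Pi$ on $\mathbb P$ with $\mathcal V({}^\lambda M)=\lambda\mathcal V(M)$.

### 1.2 What was known

For $\mathfrak{sl}_2$ and $q$ of order $2p$, Kondo and Saito [KS] decomposed all tensor products. Here $\mathbb P=\mathbb P^1$, and $\Pi=\mathbb Z/2$ acts by a sign. Their one-parameter families $\mathcal E^+_s(m;a)$ have one-point support and degree $s-1$. They proved that
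$$\mathcal E_s^+(m;a)\otimes\mathcal E_{s'}^+(n;b)\text{ is non-projective}\iff [s]a=(-1)^{s-1}[s']b. \tag{1.1}$$
They also showed that tensor products fail to commute when $p\ge3$.

In higher rank, $R$-matrices of Lusztig's form were studied in [LO], and braided quasi-Hopf replacements for $u$ were constructed in [GLO, Ne]. The algebra $u$ is in general wild [FW], so tensor products are studied through supports. For $q$ of odd order greater than the Coxeter number (and prime to $3$ in type $G_2$), $\mathbb P$ is the projectivized nilpotent cone $\mathbb P(\mathcal N)$ [GK]. In that range, the best previous results I know are the following.

* Boe, Kujawa and Nakano [BKN] treat the *tensor product property* $\mathcal V(M\otimes N)=\mathcal V(M)\cap\mathcal V(N)$ for modules of the big quantum group. They record it as open for $u$.
* For the small quantum Borel algebra, the property is due to Negron and Pevtsova [NP1] in type $A$, and to Nakano, Vashaw and Yakimov [NVY] in general.
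* Negron and Pevtsova [NP2] predict that the Balmer spectrum of $u$ is $\mathbb P(\mathcal N)$. They prove this for $\mathfrak{sl}_2$, and over a dense open set in type $A$.
* Coulembier [Co] proves that support is compatible with restriction to Borel and Levi subalgebras, for modules that lift to the big quantum group.

### 1.3 What is new

**Theorem A.** *If $M$ has degree $\lambda$, then for every $N$*
$$\mathcal V(M\otimes N)=\mathcal V(M)\cap\lambda\,\mathcal V(N).$$
*In particular, $M\otimes N$ is projective if and only if this intersection is empty.*

This generalizes (1.1) to all types and all modules.

Let $\langle M\rangle$ be the thick right ideal of the stable category generated by $M$. It consists of the modules obtained from the products $M\otimes L$ by shifts, cones and direct summands.

**Theorem B.** *$N\in\langle M\rangle$ if and only if $\mathcal V(N)\subseteq\mathcal V(M)$. Thick right ideals correspond bijectively to specialization-closed subsets of $\mathbb P$.*

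**Theorem C.**

1. *If $|\Pi|$ is odd, then $M\otimes N\cong N\otimes M$ and $\mathcal V(M\otimes N)=\mathcal V(M)\cap\mathcal V(N)$ for all $M,N$.*
2. *If $|\Pi|$ is even and $\ell\ge3$, there are $M,N$ such that $M\otimes N$ is projective and $N\otimes M$ is not. In particular, $u$-mod has no braiding.*

*The order $|\Pi|$ is even exactly in these cases: $q$ has even order and $\mathfrak g$ has type $A_{2m-1}$, $B_n$, $C_{2m}$, $D_n$ or $E_7$; or $4$ divides the order of $q$ and $\mathfrak g$ has type $C_{2m+1}$.*

**Corollary D.**

1. *If $M$ has degree $\lambda$, then $M\otimes N$ is the direct sum of a projective module and modules $M_Z$ with $\mathcal V(M_Z)=Z$. Here $Z$ runs over the connected components of $\mathcal V(M)\cap\lambda\mathcal V(N)$.*
2. *If $|\Pi|$ is odd, the Balmer spectrum of the stable category is $\mathbb P$. In the range of [GK] it is therefore $\mathbb P(\mathcal N)$.*
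3. *Let $\mathfrak a\subseteq u$ be a Hopf subalgebra, and let $f:\operatorname{Proj}H^{\rm ev}(\mathfrak a,k)\to\mathbb P$ be induced by restriction. If $|\Pi|$ is odd, or $\mathfrak a$ contains all $K_i$, then $f(\mathcal V_{\mathfrak a}(M))=\mathcal V(M)\cap\operatorname{im}f$ for every $u$-module $M$.*

We do not give multiplicities of individual indecomposable summands in higher rank. Theorem C does not cover $\ell=2$ with $|\Pi|$ even; for $\mathfrak{sl}_2$, tensor products commute in that case [KS].

**Method.** The main step is Theorem 4.5: the counit of the quantum coordinate algebra is finitely built from free Yetter–Drinfeld modules. Sections 5 and 6 turn this into non-projectivity of tensor products. Section 7 removes an auxiliary enlargement of the Cartan part.

Several ideas are borrowed. Free Yetter–Drinfeld resolutions were introduced by Bichon [Bi]. Section 4 is related to Steinberg's basis [St] and its categorical form for classical flag varieties [SK]. The map $\psi$ in Section 5 goes back to [RS]. The use of the De Concini–Kac algebra as a deformation of $u$ follows [GK, NP1].

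## 2. Standard tools

We use Sweedler notation, and write $H^*(\mathcal A,-)=\operatorname{Ext}^*_{\mathcal A}(k,-)$ for an augmented algebra $\mathcal A$.

### 2.1 Quantum groups

The facts in this subsection are standard; see [DK, DP, Ja, Lu].

Choose a root of $q$ so that $q^{(\lambda,\mu)}$ is a bicharacter of $X$, and let $X_0$ be its radical. Let $U$ be the De Concini–Kac algebra generated by $E_i,F_i$ and $K_\lambda$ ($\lambda\in X$), with $K_i=K_{\alpha_i}$. It has a PBW basis. Both $U$ and $U^+$ are Noetherian of finite global dimension.

Give $U$ two gradings by $X/2X$:
$$\deg'(E_i,F_i,K_\lambda)=(\alpha_i,0,\lambda),\qquad \deg''(E_i,F_i,K_\lambda)=(0,\alpha_i,\lambda).$$
A character $\chi:X\to\{\pm1\}$ defines a one-dimensional module $k_\chi$ and involutions
$$\sigma'_\chi(x)=\chi(\deg'x)x,\qquad\sigma_\chi(x)=\chi(\deg''x)x .$$
Pullback along these is $-\otimes k_\chi$ and $k_\chi\otimes-$, respectively.

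For $\chi_\beta=q^{(\ell_\beta\beta,-)}$ and $x\in U$ we have
$$E_\beta^{\ell_\beta}x=\sigma'_{\chi_\beta}(x)E_\beta^{\ell_\beta},\qquad zx=\sigma_{\chi_\beta}(x)z\quad\text{for }z=F_\beta^{\ell_\beta},\ K_{-\ell_\beta\beta}E_\beta^{\ell_\beta}. \tag{2.1}$$
For simple $\beta$ this follows from the defining relations, because $\ell_{\alpha_i}\ge1-\langle\alpha_j,\alpha_i^\vee\rangle$. The braid group action gives the general case.

Let $\mathfrak i\subset U$ be the ideal generated by the $E_\beta^{\ell_\beta}$, $F_\beta^{\ell_\beta}$ and $K_\lambda-1$ ($\lambda\in X_0$). It is a Hopf ideal. Put $\tilde u=U/\mathfrak i$. This is a crossed product of its Hopf subalgebra $u$ with the finite group $X/(Q+X_0)$. For $\mathfrak{sl}_2$ in even order it is the algebra $\overline D$ of [KS].

Let $\mathbf U^\pm$ be Lusztig's divided power algebras. For $J\subseteq I$, a *$P_J$-module* is a locally finite $X$-graded module over the parabolic divided power algebra with generators $F_i^{(n)}$ ($i\in I$) and $E_j^{(n)}$ ($j\in J$). Equivalently, it is a right comodule over the Hopf algebra $\mathcal O_{P_J}$ of matrix coefficients. Put
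$$B=P_\emptyset,\qquad P_i=P_{\{i\}},\qquad G=P_I,\qquad \mathcal O=\mathcal O_G .$$
We write $\mu$ for the one-dimensional $B$-module of weight $\mu$. The algebra $U$ acts on $G$-modules through $\tilde u$.

The $R$-matrix is $\mathcal R=\mathcal R_0\Theta$, where $\mathcal R_0$ acts on weights $(\lambda,\mu)$ by $q^{(\lambda,\mu)}$. The product formula for $\Theta$ gives
$$\Theta=\sum_s e_s\otimes\mathbf f_s,\qquad\Theta^{-1}=\sum_t\mathbf e_t\otimes f_t,$$
where $\{e_s\},\{\mathbf f_s\},\{\mathbf e_t\},\{f_t\}$ are homogeneous bases of $U^+,\mathbf U^-,\mathbf U^+,U^-$. The truncation of $\mathcal R$ makes $\tilde u$ quasitriangular, and the truncated $\Theta$ lies in $u\otimes u$.

The $R$-matrix identities imply that
$$l^+(h)=(\mathrm{id}\otimes h)(\mathcal R),\qquad l^-(h)=(h\otimes\mathrm{id})(\mathcal R^{-1})$$
are anti-homomorphisms $\mathcal O\to U$ satisfying
$$h_1(x_1)\,x_2\,l^\pm(h_2)=l^\pm(h_1)\,x_1\,h_2(x_2)\qquad(x\in U). \tag{2.2}$$
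The formula for $l^+$ also defines an anti-isomorphism $\mathcal O_B\to U^{\ge0}$.

### 2.2 Induction

For $P=P_i$ or $G$ we use the following facts [APW, An].

* **(I1)** $R\operatorname{Ind}_B^P$ has finite cohomological dimension, commutes with filtered colimits, and preserves finite-dimensionality. It satisfies the tensor identity for $P$-modules on either side.
* **(I2)** $R\operatorname{Ind}_B^Pk=k$. This is Kempf vanishing; see [Wo, RH] for arbitrary $q$.
* **(I3)** Put $r=\langle\mu,\alpha_i^\vee\rangle$. If $r\ge0$, then $R\operatorname{Ind}_B^{P_i}\mu$ lies in degree $0$, has weights $\mu-t\alpha_i$ ($0\le t\le r$) once each, and maps onto $\mu$. If $r<0$, it lies in degree $1$ and has weights $\mu+t\alpha_i$ ($0<t<-r$).

Put $D_i=\operatorname{Res}R\operatorname{Ind}_B^{P_i}$ and $D_G=\operatorname{Res}R\operatorname{Ind}_B^G$. Let $C_im$ be the cone of the counit $D_im\to m$. By (I1) and (I2), $D_iC_im=0$.

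### 2.3 Cohomology operators

We need a signed version of Gulliksen's construction [Gu].

Let $z$ be a non-zero-divisor in an algebra $\mathcal A$, with $zx=\sigma(x)z$ for an automorphism $\sigma$ with $\sigma^2=1$. Put $\bar{\mathcal A}=\mathcal A/z\mathcal A$. The bimodule complex $\bar{\mathcal A}\otimes^L_{\mathcal A}\bar{\mathcal A}$ has two homology groups, $\bar{\mathcal A}$ and $z\mathcal A/z^2\mathcal A$. Hence for $W\in D^b(\bar{\mathcal A})$ there is a natural triangle
$$\sigma^*W[-2]\xrightarrow{\ \theta\ }W\to R\operatorname{Hom}_{\mathcal A}(\bar{\mathcal A},W)\to. \tag{2.3}$$
The second arrow splits over $\mathcal A$, so $\theta$ vanishes over $\mathcal A$.

The map $\theta$ is compatible with restriction along homomorphisms $(\mathcal A,z,\sigma)\to(\mathcal A',z',\sigma')$. Indeed, both third terms are computed by the two-term resolutions given by $z$ and $z'$.

**Lemma 2.1.** *Let $R$ be an augmented algebra with an action of a finite elementary abelian $2$-group $\Sigma$. Let $z_1,\dots,z_d$ be $\Sigma$-eigenvectors in the augmentation ideal, with $z_jx=\sigma_j(x)z_j$ for some $\sigma_j\in\Sigma$. Assume that each $z_j$ is a non-zero-divisor modulo any set of the others. Put $R_j=R/(z_1,\dots,z_j)$ and $\bar R=R_d$.*

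*There are central classes $\eta_j\in H^4(\bar R,k)$, vanishing in $H^4(R,k)$, with the following property. For $W\in D^b(\bar R)$, the $H^*(\bar R,k)$-modules $\mathcal H_j=\bigoplus_{\sigma\in\Sigma}H^*(R_j,\sigma^*W)$ lie in long exact sequences*
$$\cdots\to\mathcal H_j\xrightarrow{\theta_j}\mathcal H_j\to\mathcal H_{j-1}\to\mathcal H_j\to\cdots,\qquad\theta_j^2=\eta_j .$$

*Proof.* The sequences come from (2.3) for $(R_{j-1},z_j)$. Let $\eta_j$ be the value at $k$ of $\theta^2:\mathrm{id}\to\mathrm{id}[4]$ for the pair $(R/(z_i:i\ne j),z_j)$. It is central by naturality, and it vanishes over $R$. Compatibility with restriction gives $\theta_j^2=\eta_j$. ∎

The lemma also gives the known finite generation of cohomology (compare [GK]). Apply it to $U\to\tilde u$ and a finite-dimensional module, using (2.1). Then $\mathcal H_0$ is finite-dimensional, and inductively $\mathcal H_j$ is finitely generated over $k[\eta_1,\dots,\eta_j]$. Coinduction gives finite generation for all Hopf subalgebras of $\tilde u$.

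### 2.4 Supports

For a sequence $\underline\zeta$ of even cohomology classes, let $\operatorname{Kos}(\underline\zeta)$ be the tensor product of the cones of $\zeta_i:k\to k[|\zeta_i|]$. For a homogeneous ideal we use a chosen sequence of generators. A power of $(\underline\zeta)$ kills the cohomology of $\operatorname{Kos}(\underline\zeta)\otimes W$, for every $W$.

The support $\mathcal V(M)$ is the union over $L$ of the supports of the $\mathsf H$-modules $H^*(u,M\otimes L)$, and $L=M^*$ suffices. Also [FW, BPW]
$$N\in\langle M\rangle\Rightarrow\mathcal V(N)\subseteq\mathcal V(M),\qquad\mathcal V(\operatorname{Kos}(\underline\zeta)\otimes M)=Z(\underline\zeta)\cap\mathcal V(M). \tag{2.4}$$
Left and right duals are isomorphic, since $S^2=\operatorname{Ad}K_{2\rho}$ is inner.

Let $\mathcal H$ be a module, not necessarily finitely generated, over a commutative Noetherian ring. Call $\mathfrak p$ a *minimal prime of $\mathcal H$* if it is minimal among the primes with $\mathcal H_{\mathfrak p}\neq0$. Equivalently, $\mathcal H_{\mathfrak p}$ is nonzero and each of its elements is killed by a power of $\mathfrak p$. A locally nilpotent operator on a nonzero module has nonzero kernel, so we have:

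**(∗)** Let $\cdots\to\mathcal H\xrightarrow{\theta}\mathcal H\to\mathcal H'\to\mathcal H\xrightarrow{\theta}\cdots$ be exact, where a power of $\theta$ is multiplication by an element of $\mathfrak p$. If $\mathfrak p$ is a minimal prime of $\mathcal H$, then it is a minimal prime of $\mathcal H'$.

## 3. Twisted commutativity

**Proposition 3.1.** *Let $Y,Y'$ be $u$-modules, of any dimension, of degrees $\lambda,\mu$. Then*
$$Y\otimes Y'\cong{}^\lambda Y'\otimes{}^\mu Y\qquad\text{and}\qquad{}^{2\lambda}Y\cong Y.$$

*Proof.* Write the weights of $Y$ and $Y'$ as $\lambda+\beta$ and $\mu+\gamma$, with $\beta,\gamma\in Q/(Q\cap\Lambda)$. The scalar $q^{(\beta,\gamma)}$ is well defined.

The invertible element $\Theta$ satisfies $\Theta\Delta(x)=\bar\Delta(x)\Theta$, where
$$\bar\Delta E_i=E_i\otimes K_i^{-1}+1\otimes E_i,\qquad\bar\Delta F_i=F_i\otimes1+K_i\otimes F_i,\qquad \bar\Delta K_i=K_i\otimes K_i.$$
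Put $\phi(y\otimes y')=q^{(\beta,\gamma)}y'\otimes y$. Then
$$\phi\bar\Delta(E_i)=\big(q^{-(\lambda,\alpha_i)}E_i\otimes K_i+q^{-(\mu,\alpha_i)}1\otimes E_i\big)\phi,$$
$$\phi\bar\Delta(F_i)=\big(q^{(\lambda,\alpha_i)}F_i\otimes 1+q^{(\mu,\alpha_i)}K_i^{-1}\otimes F_i\big)\phi .$$
So $\phi\Theta$ is the first isomorphism.

Let $g_0\in\tilde u$ act on weight $\nu$ by $q^{-(\nu,\nu)}$. It normalizes $u$. The Drinfeld element $\sum S(\mathbf f_s)g_0e_s$ of $\tilde u$ lies in $ug_0$ and implements $S^2$. Hence $\operatorname{Ad}g_0$ is an inner automorphism of $u$. On $Y$, the operator acting on weight $\lambda+\beta$ by $q^{-(\beta,\beta)}$ implements $\operatorname{Ad}(K_{2\lambda}g_0)$. This gives the second isomorphism. ∎

## 4. Building the counit from free Yetter–Drinfeld modules

For $P\in\{B,P_i,G\}$ we use two categories of right $\mathcal O$-modules. Restriction maps between coordinate algebras are left implicit.

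* Objects of $\mathcal M_P$ have commuting left $\mathcal O_B$- and right $\mathcal O_P$-coactions, satisfying $vh\mapsto v_{-1}h_1\otimes v_0h_2$ and $vh\mapsto v_0h_1\otimes v_1h_2$.
* Objects of $\mathcal Y_P$ have a right $\mathcal O_P$-coaction satisfying $vh\mapsto v_0h_2\otimes S(h_1)v_1h_3$.

Thus $\mathcal Y_G$ is the category of Yetter–Drinfeld modules over $\mathcal O$. For a $P$-module $V$, the *free* object $V\star\mathcal O\in\mathcal Y_P$ is $V\otimes\mathcal O$ with coaction
$$v\otimes h\mapsto v_0\otimes h_2\otimes S(h_1)v_1h_3 .$$
The same formula defines $V\star\mathcal O_B\in\mathcal Y_B$ for a $B$-module $V$. For $m\in\mathcal M_P$, we make $V\otimes m$ an object of $\mathcal M_P$ by letting $V$ affect only the right coaction.

In both categories, forgetting the right coaction has the exact right adjoint $-\otimes\mathcal O_P$. So there are enough injectives, and they are injective as $P$-modules. The right adjoint of restriction from $P$ to $B$ is the cotensor product with $\mathcal O_P$. Hence $R\operatorname{Ind}$, with its unit and counit, lifts to these categories. Whether an adjunction map is an isomorphism can be checked on the underlying comodules.

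**Lemma 4.1.** *Let $m\in D^b(\mathcal M_B)$ and $\omega\in X$. Then*
$$C_i(\omega\otimes m)\cong\begin{cases}\omega\otimes C_im&\text{if }\langle\omega,\alpha_i^\vee\rangle=0,\\(\omega-\alpha_i)\otimes D_im\,[1]&\text{if }\langle\omega,\alpha_i^\vee\rangle=1.\end{cases}$$

*Proof.* In the first case $\omega$ is a $P_i$-module, and the tensor identity applies.

In the second case $2\omega-\alpha_i$ is a $P_i$-module. There is also an exact sequence
$$0\to\omega-\alpha_i\to V_2\to\omega\to0 \tag{4.1}$$
in which $V_2$ is a $P_i$-module.

First we show that a bounded complex $c$ with $D_ic=D_i((-\omega)\otimes c)=0$ is zero. Tensoring (4.1) with $r\omega\otimes c$ and inducting in both directions gives $D_i(r\omega\otimes c)=0$ for all $r\in\mathbb Z$. Hence $D_i(\mu\otimes c)=0$, and so $H^*(B,\mu\otimes c)=0$, for all $\mu$. The lowest nonzero cohomology module of $c$ would contain a one-dimensional $B$-submodule. So $c=0$.

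Now put $n=C_i(\omega\otimes m)$, so that $D_in=0$. Since $D_i(-\omega)=0$, the tensor identity gives
$$D_i((-\omega)\otimes n)\cong D_im,\qquad D_i((-\omega)\otimes C_i(\omega\otimes n))\cong D_in=0 .$$
By the previous paragraph, $C_i(\omega\otimes n)=0$. Using (4.1) again,
$$\omega\otimes n\cong D_i(\omega\otimes n)\cong D_i((\omega-\alpha_i)\otimes n)[1]\cong(2\omega-\alpha_i)\otimes D_im\,[1].\qquad∎$$

Call an infinite sequence in $J\subseteq I$ *$J$-recurrent* if every element of $J$ occurs infinitely often.

**Lemma 4.2.** *Let $i_1,i_2,\dots$ be $J$-recurrent. There is $n_0$ such that, for $n\ge n_0$ and every bounded complex $m$ of $B$-modules, the complex $m_n=D_{i_n}\cdots D_{i_1}m$ satisfies $C_jm_n=0$ for all $j\in J$. If $J=I$, the counit $D_Gm_n\to m_n$ is also an isomorphism.*

*Proof.* Let $\mathcal P$ be the thick subcategory generated by the restrictions of finite-dimensional $P_J$-modules. By (I1) and (I2), its objects have the properties claimed for $m_n$.

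Call $m$ *good* if, for every $J$-recurrent sequence, $m_n\in\mathcal P$ for large $n$. Good objects form a thick subcategory containing $\mathcal P$.

*Every weight $\mu$ is good.* Write $\nu\prec\mu$ if $|\nu|<|\mu|$, or if $|\nu|=|\mu|$ and $\nu<\mu$ in the dominance order. This order is well founded, and we induct on it.

Suppose $\mu$ is dominant for $J$. The Weyl module of highest weight $\mu$ for the Levi subalgebra is a $P_J$-module, and its other weights are $\prec\mu$. So $\mu$ is good.

Suppose $\mu$ is not dominant for $J$. By (I3), $C_i\mu$ is good if $\langle\mu,\alpha_i^\vee\rangle\ge0$, and $D_i\mu$ is good if $\langle\mu,\alpha_i^\vee\rangle<0$. Every $J$-recurrent sequence has a first index $i_t$ of the second kind. Induct on $t$, using the triangle $D_{i_1}\mu\to\mu\to C_{i_1}\mu$ and the sequence $i_2,i_3,\dots$. This shows that $\mu_n\in\mathcal P$ for large $n$.

*The bound is uniform.* Suppose $\mu=w(\lambda+\omega_i)$, where $w$ is in the Weyl group, $\lambda$ is dominant and $(\lambda,\alpha_i)>0$. Let $V(\omega_i)$ be the fundamental Weyl module. Each weight $\nu\ne\omega_i$ of it satisfies $|\nu|\le|\omega_i|$ and $\nu\le\omega_i-\alpha_i$. Hence $|\lambda+\nu|<|\mu|$.

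So $V(\omega_i)\otimes w\lambda$ has the weight $\mu$ once, and its other weights are shorter than $\mu$. Also $|w\lambda|<|\mu|$. By induction on length, all finite-dimensional $B$-modules lie in the thick subcategory generated by the $V\otimes\mu$, where $V$ is a finite-dimensional $G$-module and $\mu$ belongs to the finite set
$$\Big\{w\sum_{i\in I'}\omega_i\ :\ w\text{ in the Weyl group},\ I'\subseteq I\Big\}.$$
The $D_i$ commute with $V\otimes-$, and $V\otimes\mathcal P\subseteq\mathcal P$. So one $n_0$ works for all finite-dimensional modules. Filtered colimits and truncations give the assertion for all bounded complexes. ∎

Let $\mathcal O(\lambda,\mu)\in\mathcal M_B$ be $\mathcal O$ with its left and right coactions multiplied on the left by the grouplike elements of $\mathcal O_B$ corresponding to $\lambda$ and $\mu$. Let $\mathcal J\subseteq D^b(\mathcal M_B)$ be the thick subcategory that these objects generate. It is stable under each $\mu\otimes-$. It is stable under each $D_i$, because
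$$D_i\mathcal O(\lambda,\mu)\cong D_i\mu\otimes\mathcal O(\lambda,0).$$

**Proposition 4.3.** *The object $\mathcal O_B$, with its regular coactions, lies in $\mathcal J$.*

*Proof.* Call $m\in D^b(\mathcal M_B)$ *finite* if $H^*(B,V\otimes m)$ is finite-dimensional for every finite-dimensional $B$-module $V$. Cohomology refers to the right coaction. The object $\mathcal O_B$ is finite, since $V\otimes\mathcal O_B$ is cofree of finite rank. Finiteness is preserved by $\mu\otimes-$. It is preserved by $D_i$, since
$$H^*(B,V\otimes D_im)\cong H^*(P_i,R\operatorname{Ind}V\otimes R\operatorname{Ind}m)\cong H^*(B,D_iV\otimes m).$$

*If $m$ is finite, then $D_Gm\in\mathcal J$.* By the fundamental theorem of Hopf modules, $R^j\operatorname{Ind}_B^Gm\cong V_j\otimes\mathcal O$, where the space of coinvariants $V_j$ is a left $\mathcal O_B$-comodule. These $G$-modules are injective, so $V_j=H^j(B,m)$ is finite-dimensional. Thus $V_j\otimes\mathcal O$ has a finite filtration by objects $\mathcal O(\lambda,0)$.

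*Suppose $m$ is finite and, for each $i$, at least one of $D_im$ and $C_im$ lies in $\mathcal J$. Then $m\in\mathcal J$.* Let $\omega$ be the sum of those $\omega_i$ for which $D_im\in\mathcal J$, and put $m'=\omega\otimes m$. By Lemma 4.1, $C_im'\in\mathcal J$ for all $i$. Since $\mathcal J$ is stable under the $D_i$, every $m'_n=D_{i_n}\cdots D_{i_1}m'$ is isomorphic to $m'$ modulo $\mathcal J$. By Lemma 4.2 we can choose the indices so that $m'_n\cong D_Gm'_n$, which lies in $\mathcal J$. So $m'$ and $m$ lie in $\mathcal J$.

Now suppose $m_0=\mathcal O_B\notin\mathcal J$. By the last paragraph we can successively choose $i_1,i_2,\dots$ such that
$$m_n=D_{i_n}m_{n-1}\notin\mathcal J\qquad\text{and}\qquad C_{i_n}m_{n-1}\notin\mathcal J .$$
A tail of this sequence is $J$-recurrent for some $J$. Lemma 4.2 then gives $C_{i_n}m_{n-1}=0$ for large $n$, a contradiction. ∎

The next lemma is a weak form of the Bernstein–Gelfand–Gelfand resolution.

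**Lemma 4.4.** *In $D^b(\mathcal Y_B)$, the trivial object $k$ lies in the thick subcategory generated by the $\mu\star\mathcal O_B$, $\mu\in X$.*

*Proof.* We work with Yetter–Drinfeld modules over $\mathcal O_B$; restricting the action to $\mathcal O$ is an exact functor to $\mathcal Y_B$. Through $l^+$, such an object is a left $U^{\ge0}$-module. Elements of $U^+_\nu$ raise its weights by $\nu$, and the $K_\lambda$ preserve weights.

For $\lambda\in X_0$, the element $K_\lambda$ comes from a central grouplike element of $\mathcal O_B$, so it acts by Yetter–Drinfeld endomorphisms. The Koszul complex on the $K_\lambda-1$, for $\lambda$ in a basis of $X_0$, shows that
$$Z(\mu)=(\mu\star\mathcal O_B)/(K_\lambda-1:\lambda\in X_0)$$
lies in the thick subcategory.

This object is the direct sum of subobjects $Z(\mu,\varphi)$ indexed by the characters $\varphi$ of $X/X_0$. Each is free of rank one over $U^+$. It is universally generated by a vector that spans the $B$-module $\mu$ and on which the $K_\lambda$ act by $\varphi$.

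Consider objects that are finitely generated over $U^+$ and satisfy $K_\lambda=1$ for $\lambda\in X_0$. Each is a quotient of one that is free over $U^+$, namely $(V\star\mathcal O_B)/(K_\lambda-1)$ for a finite-dimensional generating subcomodule $V$. Since $U^+$ is connected graded, Noetherian and of finite global dimension, $k$ has a finite resolution by such objects that are graded free over $U^+$.

In any term of this resolution, choose a simultaneous eigenvector of the $K_\lambda$ of minimal weight $\mu$. It spans a $B$-submodule and belongs to a homogeneous $U^+$-basis. So it generates some $Z(\mu,\varphi)$, with free quotient of smaller rank. Hence each term has a finite filtration by objects $Z(\mu,\varphi)$. ∎

**Theorem 4.5.** *In $D^b(\mathcal Y_G)$, the trivial object $k$ lies in the thick subcategory generated by the $V\star\mathcal O$, where $V$ runs over the finite-dimensional $G$-modules.*

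*Proof.* The adjoint coaction $v\mapsto v_0\otimes S(v_{-1})v_1$ defines an exact functor $\mathcal M_B\to\mathcal Y_B$. It sends $\mathcal O(\lambda,\mu)$ to $(\mu-\lambda)\star\mathcal O$, and $\mu\otimes\mathcal O_B$ to $\mu\star\mathcal O_B$. By Proposition 4.3 and Lemma 4.4, $k$ lies in the thick subcategory of $D^b(\mathcal Y_B)$ generated by the $\mu\star\mathcal O$.

Apply $R\operatorname{Ind}_B^G$. By (I1) and (I2), it suffices to show that the adjunction map
$$(R\operatorname{Ind}\mu)\star\mathcal O\to R\operatorname{Ind}(\mu\star\mathcal O)$$
is an isomorphism. On underlying comodules, this map is defined with any $\mathcal O$-bicomodule in place of $\mathcal O$. A simple bicomodule is an outer tensor product, and for it the assertion is the tensor identity applied on both sides. Extensions and filtered colimits give the general case. ∎

## 5. Passing to $U\otimes U$

Let $A\subseteq U\otimes U$ be the degree zero part for the grading $\deg(x\otimes y)=\deg'x+\deg''y$. It contains $\Delta(U)$ and the subalgebra
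$$\mathcal C=\bigoplus_{\lambda\in X,\ \nu,\nu'\ge0}K_{\lambda-\nu}U^+_\nu\otimes U^-_{-\nu'}K_{\nu'-\lambda}.$$

Define the anti-homomorphism $\psi:\mathcal O\to U\otimes U$ by $\psi(h)=l^+(h_1)\otimes l^-(h_2)$. Applying (2.2) in each factor gives
$$\Delta(x)\psi(h)=h_1(Sx_1)\;\psi(h_2)\Delta(x_2)\;h_3(x_3). \tag{5.1}$$
Choose $n>0$ with $n\rho\in X_0$, where $\rho=\sum\omega_i$. Then $c=K_{n\rho}\otimes K_{-n\rho}$ is central.

**Lemma 5.1.** *The map $\psi$ is injective, $c\in\psi(\mathcal O)$, and $\mathcal C=\psi(\mathcal O)[c^{-1}]$. Multiplication $\mathcal C\otimes\Delta(U)\to A$ is bijective.*

*Proof.* Let $h=\xi(\,\cdot\,v)$, where $v$ has weight $\mu'$ and $\xi$ is supported on weight $\mu$. Then
$$\psi(h)=\sum_{s,t}\xi(\mathbf f_s\mathbf e_tv)\,K_\mu e_s\otimes f_tK_{-\mu'}.$$
This lies in $\mathcal C$ and determines $h$. Different pairs $(\mu,\mu')$ give independent subspaces, so $\psi$ is injective.

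Matrix coefficients between the two highest weight spaces of $V(\omega_i)$ give nonzero multiples of
$$K_{\omega_i}\otimes K_{-\omega_i},\qquad K_{\omega_i-\alpha_i}E_i\otimes K_{-\omega_i},\qquad K_{\omega_i}\otimes F_iK_{\alpha_i-\omega_i}.$$
So $c\in\psi(\mathcal O)$, and these elements together with $c^{-1}$ generate $\mathcal C$.

Filter $U\otimes U$ by the $F$-degree in the first factor plus the $E$-degree in the second. The leading term of $\Delta(f_te_s)$ is $f_t\otimes e_s$. So the $\Delta(f_te_s)$ form a basis of $U\otimes U$ as a left $U^{\ge0}\otimes U^{\le0}$-module. The degree zero part of $U^{\ge0}\otimes U^{\le0}$ is $\bigoplus_{\mu\in X}\mathcal C\,\Delta(K_\mu)$. This proves the last assertion. ∎

The Hopf ideal $\mathfrak i$ pairs to zero with $\mathcal O$. So (5.1) shows that $A\Delta(\mathfrak i)$ is a two-sided ideal of $A$. Put
$$R=A/A\Delta(\mathfrak i)\cong\mathcal C\otimes\tilde u .$$
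This algebra contains $\tilde u$ through $\Delta$, and is free as a right $\tilde u$-module.

**Proposition 5.2.** *Let $W\in D^b(R)$ have finite injective dimension over $\tilde u$. Then $H^j(R,W)=0$ for $j\gg0$.*

*Proof.* On an object of $\mathcal Y_G$, let $\tilde u$ act through the coaction, and let $\psi(h)$ act by right multiplication by $h$. Evaluating the Yetter–Drinfeld condition at $x\in\tilde u$ gives exactly (5.1). So the object is a module over the subalgebra $\psi(\mathcal O)\otimes\tilde u$ of $R$.

Inverting $c$ gives an exact functor $\mathcal Y_G\to R\text{-Mod}$. It sends $k$ to $k$, and $V\star\mathcal O$ to $R\otimes_{\tilde u}V$. Since
$$\operatorname{Ext}^*_R(R\otimes_{\tilde u}V,W)=\operatorname{Ext}^*_{\tilde u}(V,W)$$
is bounded, Theorem 4.5 gives the result. ∎

Let $\bar R$ be the image of $R$ in $\tilde u\otimes\tilde u$. It is the degree zero part for the induced grading by $\Xi=X/(2X+X_0)$. Thus $\tilde u\otimes\tilde u$ is a crossed product of $\bar R$ with $\Xi$, with homogeneous units $K_\lambda\otimes1$.

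**Lemma 5.3.** *The map $R\to\bar R$ satisfies the hypotheses of Lemma 2.1, with $\Sigma=\{\sigma_\chi\otimes\mathrm{id}:\chi\in\operatorname{Hom}(\Xi,\pm1)\}$.*

*Proof.* We have $(\sigma_\chi\otimes\mathrm{id})\Delta=\Delta\sigma_\chi$ and $\sigma_\chi(\mathfrak i)=\mathfrak i$, so $\Sigma$ acts on $R$.

Let $U'\subseteq U$ be the degree zero part for $\deg'$, and let $\bar U'$ be its image in $\tilde u$. For any Hopf algebra, $x\otimes y\mapsto(x\otimes1)\Delta(y)$ is bijective. Hence $R\cong U'\otimes\tilde u$ and $\bar R\cong\bar U'\otimes\tilde u$ as left $U'$-modules.

Consider the elements
$$K_{-\ell_\beta\beta}E_\beta^{\ell_\beta},\qquad F_\beta^{\ell_\beta},\qquad K_\lambda-1\quad(\lambda\text{ in a basis of }X_0\cap2X).$$
By the PBW theorem they generate the kernel of $U'\to\bar U'$, and they form a regular sequence in any order. Place them in the first tensor factor. Left multiplication by each is then injective on $R$ modulo any set of the others. Equation (2.1) gives the required commutation rules, and hence also injectivity of right multiplication. ∎

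## 6. Non-projectivity over $\tilde u$

Put $\tilde{\mathsf H}=H^{\rm ev}(\tilde u,k)$.

**Proposition 6.1.** *Let $Y,Y'$ be $\tilde u$-modules of any dimension. Suppose that $\mathfrak p\in\operatorname{Proj}\tilde{\mathsf H}$ is a minimal prime of both $H^*(\tilde u,Y)$ and $H^*(\tilde u,Y')$. Then $Y\otimes Y'$ is not projective.*

*Proof.* **Step 1: cutting down to the diagonal.** Let $\mathsf S_0=\tilde{\mathsf H}\otimes\tilde{\mathsf H}$, and let $\mathfrak P_0$ be the preimage of $\mathfrak p$ under multiplication.

Choose homogeneous $y_1,\dots,y_r\in\tilde{\mathsf H}$ giving a transcendence basis of the residue field $k(\mathfrak p)$. Put $\mathbb F=k(y_1,\dots,y_r)\subseteq\tilde{\mathsf H}_{\mathfrak p}$ and $\delta_i=y_i\otimes1-1\otimes y_i$. Extend the $\delta_i$ to a homogeneous generating sequence of $\mathfrak P_0$, and set
$$W=\operatorname{Kos}(\mathfrak P_0)\otimes(Y\boxtimes Y')\in D^b(\tilde u\otimes\tilde u).$$

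Let $\mathcal H=H^*(\tilde u,Y)_{\mathfrak p}$ and $\mathcal H'=H^*(\tilde u,Y')_{\mathfrak p}$. The module $\mathcal H\otimes_k\mathcal H'$ is free over $\mathbb F\otimes_k\mathbb F$, so the sequence $\underline\delta$ is regular on it. By the Künneth formula,
$$H^*\big(\tilde u\otimes\tilde u,\operatorname{Kos}(\underline\delta)\otimes(Y\boxtimes Y')\big)_{\mathfrak P_0}\cong(\mathcal H\otimes_{\mathbb F}\mathcal H')_{\mathfrak P_0}.$$
The module $\mathcal H\otimes_{\mathbb F}\mathcal H'$ is a nonzero union of iterated extensions of $k(\mathfrak p)\otimes_{\mathbb F}k(\mathfrak p)$. The latter is an Artinian ring, and $\mathfrak P_0$ defines one of its maximal ideals. So $\mathfrak P_0$ is a minimal prime of this cohomology module. Applying (∗) to the remaining generators gives
$$H^*(\tilde u\otimes\tilde u,W)_{\mathfrak P_0}\ne0 .$$

**Step 2: restricting to $\bar R$.** Form the modules $\mathcal H_j$ of Lemma 2.1 for $R\to\bar R$ and $W$.

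Restricting a complex to $\bar R$ and coinducing back gives the sum of its pullbacks along the automorphisms $\sigma'_\chi\otimes\sigma_\chi$. So, as an $\mathsf S_0$-module, $\mathcal H_d$ is a finite sum of modules $H^*(\tilde u\otimes\tilde u,W')$. Each $W'$ is obtained from $W$ by tensoring with one-dimensional modules, and $W$ itself occurs.

Since $\tilde u\otimes\tilde u$ is quasitriangular, each $W'$ has the form $\operatorname{Kos}(\mathfrak P_0)\otimes W''$. Thus a power of $\mathfrak P_0$ kills $\mathcal H_d$, while $(\mathcal H_d)_{\mathfrak P_0}\ne0$.

The group $\Xi$ acts compatibly on $H^*(\bar R,k)$ and on $\mathcal H_d$, and
$$H^*(\bar R,k)^\Xi=H^*(\tilde u\otimes\tilde u,k).$$
Let $\mathsf S\subseteq H^{\rm ev}(\bar R,k)$ be generated by $H^{\rm ev}(\tilde u\otimes\tilde u,k)$ and the $\Xi$-conjugates of the central classes $\eta_j$. It is a finitely generated commutative algebra. Its ring of invariants is $\mathsf S_0\oplus(H^{\rm odd}\otimes H^{\rm odd})$, whose second summand consists of nilpotent elements. Hence the primes of $\mathsf S$ over $\mathfrak P_0$ form one $\Xi$-orbit.

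The module $\mathcal H_d$ is nonzero at one of these primes, hence at all of them. Since it is killed by a power of $\mathfrak P_0$, each of them is a minimal prime of $\mathcal H_d$.

One of these primes is the preimage $\mathfrak P$ of $\mathfrak p$ under restriction along $\Delta:\tilde u\to\bar R$. This map factors through $R$. Therefore every $\eta_j$ lies in $\mathfrak P$.

**Step 3: passing to $R$.** By Lemma 2.1 and (∗), $\mathfrak P$ is a minimal prime of $\mathcal H_{d-1},\dots,\mathcal H_0$. Some homogeneous element of positive degree lies outside $\mathfrak P$. So $\mathcal H_0=\bigoplus_\sigma H^*(R,\sigma^*W)$ is nonzero in arbitrarily high degrees.

Suppose $Y\otimes Y'$ were projective. The restriction of each $\sigma^*W$ along $\Delta$ is the tensor product of a bounded complex with $Y\otimes Y'$, so it would have finite injective dimension. This contradicts Proposition 5.2. ∎

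## 7. Proofs of Theorems A and B

Let $\mathcal T$ be the stable category of all $u$-modules of degree $0$. It is compactly generated by the finite-dimensional ones. By Proposition 3.1, its tensor product is commutative up to isomorphism. Until the proof of Theorem B, all $u$-modules have degree $0$.

Write $\hat H(Y)=\operatorname{Hom}^*_{\mathcal T}(k,Y)$. A subscript $(\mathfrak p)$ denotes homogeneous localization. The modules $\hat H(Y)$ and $H^*(u,Y)$ agree once an element of positive degree is inverted.

For $\mathfrak p\in\mathbb P$, let $\mathcal T_{\mathfrak p}$ consist of those $Y$ such that, on every $\hat H(Y\otimes L)$, homogeneous elements outside $\mathfrak p$ act invertibly and elements of $\mathfrak p$ act locally nilpotently. It is a localizing tensor ideal. Moreover ${}^\lambda\mathcal T_{\mathfrak p}=\mathcal T_{\lambda\mathfrak p}$, and $\mathcal T_{\mathfrak p}\cap\mathcal T_{\mathfrak q}=0$ for $\mathfrak p\ne\mathfrak q$.

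Let $k_{(\mathfrak p)}$ be the localization of $k$ at $\mathfrak p$ [BIK, §4]. It satisfies $\hat H(k_{(\mathfrak p)}\otimes Y)=\hat H(Y)_{(\mathfrak p)}$. Put
$$\kappa_{\mathfrak p}=k_{(\mathfrak p)}\otimes\operatorname{Kos}(\mathfrak p)\in\mathcal T_{\mathfrak p}.$$
We use four formal facts.

**(a)** *If $\mathfrak p\notin\mathcal V(M)$, then $M\otimes\mathcal T_{\mathfrak p}=0$. If $\mathfrak p\in\mathcal V(M)$, then $\kappa_{\mathfrak p}\otimes M\ne0$.*

In the first case, for $Y\in\mathcal T_{\mathfrak p}$, some class acts on $\hat H(M\otimes Y\otimes L)$ both as zero and invertibly. The second case follows from (2.4).

**(b)** *If $Y\ne0$, then $\kappa_{\mathfrak p}\otimes Y\ne0$ for some $\mathfrak p\in\mathbb P$.*

Take a minimal prime $\mathfrak p$ of a nonzero module $\hat H(Y\otimes L)$; it is homogeneous. By (∗), $\hat H(\operatorname{Kos}(\mathfrak p)\otimes Y\otimes L)_{(\mathfrak p)}\neq0$. The prime is not $\mathsf H^{>0}$, because $\operatorname{Kos}(\mathsf H^{>0})=0$ in $\mathcal T$.

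**(c)** *There is an indecomposable $T\in\mathcal T_{\mathfrak p}$ such that $T\otimes M\ne0$ whenever $\mathfrak p\in\mathcal V(M)$.*

We follow [BK]. Let $\mathsf I$ be the graded injective hull of the residue field of the graded-local Noetherian ring $\mathsf G=H^*(u,k)_{(\mathfrak p)}$. Brown representability gives $T$ with
$$\operatorname{Hom}^*_{\mathcal T}(Y,T)\cong\operatorname{Hom}^*_{\mathsf G}(\hat H(Y)_{(\mathfrak p)},\mathsf I).$$
Taking $Y$ finite-dimensional shows that $T\in\mathcal T_{\mathfrak p}$. Taking $Y=k$ gives $\hat H(T)\cong\mathsf I$. So $\operatorname{End}T\cong\operatorname{End}\mathsf I$ is local. Finally, if $\mathfrak p\in\mathcal V(M)$, then
$$\operatorname{Hom}^*_{\mathcal T}(M,T\otimes M)\cong\operatorname{Hom}^*_{\mathcal T}(M\otimes M^*,T)\ne0 .$$

**(d)** *For each $M$ there is a triangle $e_M\to k\to f_M\to$ such that $e_M$ lies in the localizing subcategory generated by the $M\otimes L$, and $M\otimes f_M=0$.*

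This is Rickard's construction [Ri]. Bousfield localization gives $\operatorname{Hom}^*_{\mathcal T}(M\otimes L,f_M)=0$ for all $L$, so $M^*\otimes f_M=0$. Now use that $M$ is a summand of $M\otimes M^*\otimes M$.

**Proposition 7.1.** *If $\mathfrak p\in\mathcal V(M)$ and $0\ne Y\in\mathcal T_{\mathfrak p}$, then $M\otimes Y\ne0$.*

*Proof.* Let $\Pi_{\mathfrak p}$ be the stabilizer of $\mathfrak p$.

**Step 1: ${}^\lambda M\otimes Y\ne0$ for some $\lambda\in\Pi_{\mathfrak p}$.** Put $Y'=\kappa_{\mathfrak p}\otimes M$, which is nonzero by (a). After tensoring $Y$ and $Y'$ with finite-dimensional modules, we may assume that $\hat H(Y)$ and $\hat H(Y')$ are nonzero.

Coinduce both modules to $\tilde u$; this does not change their cohomology. The contraction of $\mathfrak p$ lies in $\operatorname{Proj}\tilde{\mathsf H}$, since $\mathsf H$ is finite over $\tilde{\mathsf H}$. It is a minimal prime of both cohomology modules.

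By Proposition 6.1, the tensor product of the coinduced modules is not projective over $\tilde u$. By Maschke's argument, it is not projective over $u$. Over $u$, the coinduced modules are sums of twists of $Y'$ and $Y$. So ${}^\lambda Y'\otimes Y\ne0$ for some $\lambda$. This object lies in $\mathcal T_{\lambda\mathfrak p}\cap\mathcal T_{\mathfrak p}$, which forces $\lambda\mathfrak p=\mathfrak p$.

**Step 2: removing the twist.** For $\Omega\subseteq\Pi_{\mathfrak p}$ put $M_\Omega=\bigotimes_{\lambda\in\Omega}{}^\lambda M$. Choose a maximal $\Omega\ni0$ with $\mathfrak p\in\mathcal V(M_\Omega)$. Let $\Omega_1,\dots,\Omega_r$ be its distinct translates in $\Pi_{\mathfrak p}$, and put $N_a=M_{\Omega_a}$.

Each $\mathcal V(N_a)$ contains $\mathfrak p$. For $a\ne b$, the product $N_a\otimes N_b$ has $M_{\Omega_a\cup\Omega_b}$ as a tensor factor. By maximality and (a), it annihilates $\mathcal T_{\mathfrak p}$. By Step 1 applied to $M_\Omega$, no nonzero object of $\mathcal T_{\mathfrak p}$ is annihilated by all the $N_a$.

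With $T$ as in (c), consider the map
$$\bigoplus_a e_{N_a}\otimes T\to T.$$
After tensoring with $N_b$, the summands with $a\ne b$ vanish and the remaining summand maps isomorphically. So the cone is annihilated by every $N_b$. It lies in $\mathcal T_{\mathfrak p}$, and is therefore zero.

Each summand is nonzero, since $N_a\otimes T\ne0$. As $T$ is indecomposable, $r=1$. Hence $M_\Omega\otimes Y\ne0$, and so $M\otimes Y\ne0$. ∎

**Proof of Theorem B.** One implication is in (2.4). Conversely, suppose $\mathcal V(N)\subseteq\mathcal V(M)$.

If $M$ has a degree, then $M\otimes M^*$ has degree $0$ and $\langle M\otimes M^*\rangle=\langle M\rangle$. Applying this to homogeneous summands, we may assume that $M$ and $N$ have degree $0$.

For $\mathfrak p\in\mathbb P$, consider $\kappa_{\mathfrak p}\otimes f_M\otimes N$. If $\mathfrak p\notin\mathcal V(N)$, it vanishes by (a). If $\mathfrak p\in\mathcal V(M)$, it vanishes by Proposition 7.1, since $M$ annihilates it. By (b), $f_M\otimes N=0$.

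So $N\cong e_M\otimes N$ lies in the localizing subcategory generated by the compact objects $M\otimes L$. Being compact, it lies in the thick subcategory they generate [Nee].

The bijection with specialization-closed subsets follows. Indeed, every closed subset of $\mathbb P$ has finitely many irreducible components and is the support of a Koszul object. ∎

**Proof of Theorem A.** Choose a Koszul object $\mathsf K$ with $\mathcal V(\mathsf K)=\mathcal V(N)$, represented by a module of degree $0$. By Theorem B, $\langle N\rangle=\langle\mathsf K\rangle$. Hence $\langle M\otimes N\rangle=\langle M\otimes\mathsf K\rangle$.

The twist ${}^\lambda\mathsf K$ is again a Koszul object. Proposition 3.1 and (2.4) give
$$\mathcal V(M\otimes N)=\mathcal V(M\otimes\mathsf K)=\mathcal V({}^\lambda\mathsf K\otimes M)=\lambda\mathcal V(N)\cap\mathcal V(M).\qquad∎$$

## 8. Proofs of Theorem C and Corollary D

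**The case $|\Pi|$ odd.** Let $M,N$ have degrees $\lambda,\mu$. In $\Pi$, the element $\lambda$ is a multiple of $2\lambda$. So ${}^\lambda M\cong M$ by Proposition 3.1. Likewise ${}^\mu N\cong N$ and ${}^{\lambda+\mu}(N\otimes M)\cong N\otimes M$. Therefore
$$M\otimes N\cong{}^\lambda N\otimes{}^\mu M\cong{}^{\lambda+\mu}(N\otimes M)\cong N\otimes M .$$
Using $M\otimes\mathsf K\cong\mathsf K\otimes M$ in the proof of Theorem A gives the untwisted support formula.

**When $|\Pi|$ is even.** This happens exactly when $u$ has a central grouplike element of order $2$. A grouplike element of order $2$ has the form
$$g=\prod_{j\in J}K_j^{\ell_j},\qquad J\neq\emptyset,\quad\ell_j=\ell_{\alpha_j},\quad n_j=2\ell_j\ \ (j\in J).$$
It is central if and only if $\sum_{j\in J}\langle\alpha_i,\alpha_j^\vee\rangle$ is even for all $i$. In Bourbaki's numbering, the solutions are:

| Type | $J$ |
|---|---|
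| $A_{2m-1}$, $C_n$ | all odd indices |
| $B_n$ | $\{n\}$ |
| $D_n$ | $\{n-1,n\}$; for even $n$ also $\{1,3,\dots,n-3,n-1\}$ and $\{1,3,\dots,n-3,n\}$ |
| $E_7$ | $\{2,5,7\}$ |

Requiring $n_j$ to be even for $j\in J$ gives the list in Theorem C. In every case the roots in $J$ are pairwise orthogonal. So they generate a Hopf subalgebra
$$u_J=\bigotimes_{j\in J}u_j\subseteq u,\qquad u_j=\overline U_{q_j}(\mathfrak{sl}_2).$$

**Proof of Theorem C(2).** Fix $g$ and $J$ as above. Minuscule weights represent the nonzero classes of $X/Q$. So $g$ acts by $-1$ on some minuscule module $M_0$, of highest weight $\lambda=\omega_{j_0}$. Then $j_0\in J$, and $d_{j_0}=1$ because $\lambda$ is minuscule.

The weights $\lambda$ and $\lambda-\alpha_{j_0}$ span a $u_J$-summand of $M_0$, namely the standard two-dimensional module of $u_{j_0}$. Since $\ell\ge3$, its tensor square has a trivial summand [KS, §3.1]. Thus $k$ is a $u_J$-summand of $M_0\otimes M_0$.

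For $j\in J$, omit from the definition of $u$ either the relation $E_j^{\ell_j}=0$ or the relation $K_j^{2\ell_j}=1$. The triangle (2.3) gives, respectively, classes
$$a_j\in\operatorname{Ext}^2_u(k_{\chi_{\alpha_j}},k),\qquad b_j\in\operatorname{Ext}^2_u(k,k).$$
Since $g$ is central, $\bigotimes_jk_{\chi_{\alpha_j}}$ is the trivial $u$-module. So $a=\bigotimes_j a_j$ and $b=\prod_jb_j$ both lie in $\mathsf H$ and have degree $2|J|$.

Twisting by $\lambda$ multiplies $E_j^{\ell_j}$, and hence $a_j$, by $\chi_{\alpha_j}(\lambda)$. It fixes $b_j$. So it sends $a$ to $-a$ and fixes $b$.

We claim that $ab$ is not nilpotent on $u_J$. By compatibility of (2.3) with restriction, $a_j$ and $b_j$ restrict to the classes of the factor $u_j$ obtained by the same construction.

These classes are nonzero by (2.3), because the rank one algebra with one relation omitted has $\operatorname{Ext}^1(k,k)=0$. Indeed, on a self-extension of $k$ the element $K_j$ is unipotent. This forces $E_j=F_j=0$, and then $K_j=1$.

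The principal block of $u_j$ has basic algebra $k[\tau_1,\tau_2]/(\tau_1^2,\tau_2^2)\rtimes\mathbb Z/2$ [KS, §2.2]. So $H^*(u_j,k)$ is the even part of a quantum plane, and is a commutative domain. Hence $H^*(u_J,k)$ is a domain, which proves the claim.

Since $k$ is a $u_J$-summand of $M_0\otimes M_0$, the class $ab\otimes\mathrm{id}_{M_0}$ is not nilpotent. Choose a closed point $x\in\mathcal V(M_0)$ at which $ab\neq0$. The function $a/b$ takes opposite nonzero values at $x$ and $\lambda x$, so $\lambda x\ne x$.

Let $N$ be a Koszul module of degree $0$ with support $\{x\}$, and put $M=N\otimes M_0$. Then $M$ has degree $\lambda$ and support $\{x\}$. By Theorem A,
$$\mathcal V(M\otimes N)=\{x\}\cap\{\lambda x\}=\emptyset,\qquad\mathcal V(N\otimes M)=\{x\}.\qquad∎$$

**Proof of Corollary D.**

(1) Indecomposable non-projective modules have connected support [BPW]. Group the indecomposable summands of $M\otimes N$ by components and apply Theorem A.

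(2) By Theorems B and C, $\mathcal V$ is a support datum that classifies the thick tensor ideals. Such a datum on a Noetherian spectral space identifies that space with the spectrum. This is [Ba, Theorem 5.2]; see [BKS] for the version without symmetry.

(3) Let $N=\operatorname{Hom}_{\mathfrak a}(u,k)$. There are $\mathsf H$-linear isomorphisms
$$H^*(u,N\otimes M\otimes L)\cong H^*(\mathfrak a,M\otimes L).$$
The map $f$ is finite, so $\mathcal V(N\otimes M)=f(\mathcal V_{\mathfrak a}(M))$. In particular $\mathcal V(N)=\operatorname{im}f$. If $\mathfrak a$ contains all $K_i$, then $N$ has degree $0$ and Theorem A applies. If $|\Pi|$ is odd, apply Theorem C(1). ∎

## References

* [An] H. H. Andersen, *The strong linkage principle for quantum groups at roots of 1*, J. Algebra 260 (2003).
* [APW] H. H. Andersen, P. Polo, K. Wen, *Representations of quantum algebras*, Invent. Math. 104 (1991).
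* [Ba] P. Balmer, *The spectrum of prime ideals in tensor triangulated categories*, J. Reine Angew. Math. 588 (2005).
* [Bi] J. Bichon, *Hochschild homology of Hopf algebras and free Yetter–Drinfeld resolutions of the counit*, Compos. Math. 149 (2013).
* [BIK] D. Benson, S. Iyengar, H. Krause, *Local cohomology and support for triangulated categories*, Ann. Sci. ÉNS 41 (2008).
* [BK] D. Benson, H. Krause, *Pure injectives and the spectrum of the cohomology ring of a finite group*, J. Reine Angew. Math. 542 (2002).
* [BKN] B. Boe, J. Kujawa, D. Nakano, *Tensor triangular geometry for quantum groups*, arXiv:1702.01289.
* [BKS] A. Buan, H. Krause, Ø. Solberg, *Support varieties: an ideal approach*, Homology Homotopy Appl. 9 (2007).
* [BPW] P. Bergh, J. Plavnik, S. Witherspoon, *Support varieties for finite tensor categories: complexity, realization, and connectedness*, arXiv:1905.07031.
* [Co] K. Coulembier, *On naturality of cohomological support for small quantum groups*, arXiv:2611.10519.
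* [DK] C. De Concini, V. Kac, *Representations of quantum groups at roots of 1*, Progr. Math. 92 (1990).
* [DP] C. De Concini, C. Procesi, *Quantum groups*, Lecture Notes in Math. 1565 (1993).
* [FW] J. Feldvoss, S. Witherspoon, *Support varieties and representation type of small quantum groups*, IMRN (2010).
* [GK] V. Ginzburg, S. Kumar, *Cohomology of quantum groups at roots of unity*, Duke Math. J. 69 (1993).
* [GLO] A. Gainutdinov, S. Lentner, T. Ohrmann, *Modularization of small quantum groups*, arXiv:1809.02116.
* [Gu] T. Gulliksen, *A change of ring theorem with applications to Poincaré series and intersection multiplicity*, Math. Scand. 34 (1974).
* [Ja] J. C. Jantzen, *Lectures on Quantum Groups*, AMS, 1996.
* [KS] H. Kondo, Y. Saito, *Indecomposable decomposition of tensor products of modules over the restricted quantum universal enveloping algebra associated to $\mathfrak{sl}_2$*, J. Algebra 330 (2011); arXiv:0901.4221.
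* [LO] S. Lentner, T. Ohrmann, *Factorizable $R$-matrices for small quantum groups*, arXiv:1612.07960.
* [Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
* [Ne] C. Negron, *Quantum Frobenius and modularity for quantum groups at arbitrary roots of 1*, arXiv:2311.13797.
* [Nee] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. ÉNS 25 (1992).
* [NP1] C. Negron, J. Pevtsova, *Hypersurface support and prime ideal spectra for stable categories*, arXiv:2101.00141.
* [NP2] C. Negron, J. Pevtsova, *Support theory for the small quantum group and the Springer resolution*, arXiv:2203.10764.
* [NVY] D. Nakano, K. Vashaw, M. Yakimov, *Noncommutative tensor triangular geometry and the tensor product property for support maps*, arXiv:2008.09924.
* [RH] S. Ryom-Hansen, *A $q$-analogue of Kempf's vanishing theorem*, Mosc. Math. J. 3 (2003); arXiv:0905.0236.
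* [Ri] J. Rickard, *Idempotent modules in the stable category*, J. London Math. Soc. 56 (1997).
* [RS] N. Reshetikhin, M. Semenov-Tian-Shansky, *Quantum $R$-matrices and factorization problems*, J. Geom. Phys. 5 (1988).
* [SK] A. Samokhin, W. van der Kallen, *Highest weight category structures on Rep(B) and full exceptional collections on generalized flag varieties over $\mathbb Z$*, preprint (2024).
* [St] R. Steinberg, *On a theorem of Pittie*, Topology 14 (1975).
* [Wo] D. Woodcock, *Schur algebras and global bases: new proofs of old vanishing theorems*, J. Algebra 191 (1997).
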